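# The partition function of the Ising p-spin glass in its one-step replica symmetry breaking phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fluctuations of the partition function of the Ising pure $p$-spin glass, for every $p\ge3$, at all temperatures strictly between the glass transition and the Gardner transition. After an explicit normalisation, $Z_N$ converges to a positive stable law. The free energies of the pure states converge to a Poisson process. We obtain $\mathbb E\log Z_N$ up to $o(1)$ and show that $\operatorname{Var}\log Z_N\to\frac{\pi^2}{6}(m^{-2}-1)$, where $m$ is the Parisi parameter. No perturbation is added to the Hamiltonian.

## 1. Introduction

Fix $p\ge3$ and $\beta>0$. On $\Sigma_N=\{\pm1\}^N$ let
$$H(\sigma)=\beta N^{-(p-1)/2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad Z_N=\sum_\sigma e^{H(\sigma)},$$
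with independent standard Gaussian couplings. The covariance of $H$ is $N\xi(R(\sigma,\tau))$, where $R(\sigma,\tau)=\sigma\cdot\tau/N$ and $\xi(x)=\beta^2x^p$. Put $\theta(x)=x\xi'(x)-\xi(x)$.

### Previous results

Derrida [7] introduced the random energy model (REM) as the limit $p\to\infty$ of this model. The limit law of the partition function is known at all temperatures for the REM [4], for its hierarchical generalisation [3], and for the latter in an external field [2]. At low temperature it is an integral against a Poisson process or cascade. These proofs use the independence built into the models. The underlying question is whether the $p$-spin model itself behaves in the same way.

The best previous results are as follows.

- The limit of $N^{-1}\log Z_N$ is given by the Parisi formula [9, 18, 13]. Zhou [21, 22] established the phase diagram predicted by Gardner [8]. There are $\beta_1<\beta_2$ such that the Parisi measure is $\delta_0$ for $\beta\le\beta_1$ and has two atoms for $\beta_1<\beta\le\beta_2$.
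- Limit theorems for $\log Z_N$ are known at high temperature [4, 5], and for even $p$ in an external field [24]. In both cases the limit is Gaussian.
- At low temperature, Talagrand constructed pure states for large $p$ [20, Vol. II]. The Ghirlanda–Guerra identities give Poisson–Dirichlet weights for perturbed or generic models [20, 14]. These results concern normalised weights and do not give the law of $Z_N$.
- For the *spherical* pure $p$-spin model, Subag and Zeitouni [17] found the extremal process of critical values. Subag [16] found the logarithmic correction to $\log Z_N$, and proved tightness, at sufficiently low temperature. Both works count critical points on the sphere.
- For $p=2$ the low-temperature fluctuations are of a different kind. They were studied in [6, 1], and the preprints [12] obtain the scale $N^{1/6}$ and a limit law.

Finite-size corrections in one-step phases have also been studied by the replica method [23]. To my knowledge, for Ising spins with $p\ge3$ and no field, even the order of the fluctuations of $\log Z_N$ had not been proved at any $\beta>\beta_1$.

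### The result

Given $m,q\in(0,1)$, put $v=\xi'(q)$. Let $(Y_w)$ be a Brownian motion. Let $\mathbb E_*$ denote expectation under the law whose density on $[0,w]$, for each $w\ge v$, is proportional to $\cosh^{m-1}(Y_v)\cosh(Y_w)$. Set
$$T_w=\mathbb E_*[\tanh Y_v\mid Y_w]\ \ (w\le v),\qquad T_w=\tanh Y_w\ \ (w\ge v),\qquad T=T_v,$$
$$\gamma(w)=\mathbb E_*T_w^2,\qquad f(u)=\int_0^u\big(\gamma(\xi'(x))-x\big)\xi''(x)\,dx .$$
We assume the strict form of the optimality condition for a two-atom Parisi measure:

**(H)** For some $m,q\in(0,1)$, we have $f(q)=0$, $\ f<0$ on $(0,1]\setminus\{q\}$, and $\xi''(q)\,\mathbb E_*(1-T^2)^2<1$.

By [22, Propositions 3.2, 3.3 and Section 3.3], **(H) holds for every $p\ge3$ and every $\beta\in(\beta_1,\beta_2)$.** This is our only use of the preprint [22]. Independently, Section 9 verifies (H) for every fixed $\beta>\sqrt{2\log2}$ and all large $p$.

With $g$ a standard Gaussian variable, define
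$$\Phi(s,x)=\log\mathbb E\big(2\cosh(\sqrt{\xi'(x)}\,g)\big)^s+\tfrac s2\big(\xi(1)-\xi'(x)\big)+\tfrac{s(1-s)}2\theta(x).$$
Under (H), $f'(q)=0$, so $\mathbb E_*T^2=q$. Since $f$ is maximal at $0$ and $q$, the Parisi measure is $m\delta_0+(1-m)\delta_q$ ([10]; [21, Theorem 3]). The Parisi formula therefore reads
$$N^{-1}\mathbb E\log Z_N\to\mathcal P:=\Phi(m,q)/m. \tag{1.1}$$

Put $r=\mathbb E_*T^4$ and
$$c_R=1-2q+r,\quad c_A=c_R-(2-m)(q-r),\quad c_L=c_R-(1-m)\big[2(q-r)+\tfrac m2(r-q^2)\big].$$
Let $\lambda_j=1-\xi''(q)c_j$. Then $\lambda_L,\lambda_A\ge\lambda_R>0$. Define
$$K=\lambda_L^{-1/2}\lambda_A^{(1-m)/2}\lambda_R^{m(3-m)/4},$$
$$\varsigma^2=\operatorname{Var}_*(\log\cosh Y_v)-\theta(q)-\frac{m(1-m)\xi''(q)}{2\lambda_L}\operatorname{Cov}_*(T^2,\log\cosh Y_v)^2 .$$
We will show that $\varsigma^2>0$. Finally, let $k=1$ for odd $p$ and $k=2$ for even $p$, and put
$$\kappa=\frac{K}{\varsigma\sqrt{2\pi}},\qquad c_*=\frac{k^{m-1}\kappa\,\Gamma(1-m)}{m},\qquad b_N=N\mathcal P-\frac{\log N}{2m}.$$

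**Theorem 1.** *Let $p\ge3$ and assume (H).*

**(a)** *$e^{-b_N}Z_N$ converges in law to $c_*^{1/m}\mathsf S$, where $\mathbb Ee^{-\lambda\mathsf S}=e^{-\lambda^m}$.*

**(b)** *For every real $\lambda<m$, $\ \mathbb E(e^{-b_N}Z_N)^\lambda\to c_*^{\lambda/m}\,\Gamma(1-\lambda/m)/\Gamma(1-\lambda)$. In particular, with $\gamma_E$ Euler's constant,*
$$\mathbb E\log Z_N=N\mathcal P-\frac{\log N}{2m}+\frac{\log c_*}{m}+\gamma_E\Big(\frac1m-1\Big)+o(1),\qquad \operatorname{Var}\log Z_N\to\frac{\pi^2}{6}\Big(\frac1{m^2}-1\Big).$$

**(c)** *For every small $\varepsilon>0$ there are $c>0$ and random disjoint sets $S_\alpha\subset\Sigma_N$, occurring in pairs $\pm S_\alpha$ when $p$ is even, with the following properties.*

- *With probability at least $1-e^{-cN}$, they carry all but $e^{-cN}$ of the Gibbs measure.*
- *The Gibbs measures $G_\alpha$ conditioned on the $S_\alpha$ satisfy*
$$G_\alpha\otimes G_{\alpha'}\big(|R-q_{\alpha\alpha'}|\ge\varepsilon\big)\le e^{-cN}. \tag{1.2}$$
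*Here $q_{\alpha\alpha}=q$, $\ q_{\alpha\alpha'}=-q$ for the two members of a pair, and $q_{\alpha\alpha'}=0$ otherwise.*
- *The numbers $y_\alpha=\log\sum_{S_\alpha}e^{H(\sigma)}-b_N$, listed once per pair when $p$ is even, converge to a Poisson process of intensity $(\kappa/k)e^{-my}dy$. The ranked Gibbs weights of the states (of the pairs, when $p$ is even) converge to the Poisson–Dirichlet law $\mathrm{PD}(m,0)$.*

### Method

We count pure states through the smooth quantity $\sum_\sigma e^{H(\sigma)}Z(\sigma)^{s-1}$, where $Z(\sigma)$ is the partition function of a ball around $\sigma$. It stands in for the sum of the $s$-th powers of the weights of the states. The associated size-biased law is log-concave given $\sigma$. This lets us compute the mean up to a factor $1+o(1)$ without truncation (Section 4). Integration by parts then gives a local limit theorem for the free energy of one state (Section 5). Combined with the Poincaré inequality, it gives the Palm identity that characterises the Poisson process (Section 7). Odd $p$ requires an exponential form of the positivity of overlaps (Lemma 4).

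Several tools are borrowed: Guerra's interpolation [9] for fractional moments [19], Talagrand's two-replica bound [18], and his second-moment cavity computation [20, Vol. I, Ch. 1]. Log-concavity given a spin configuration, combined with gauge symmetry, is used for the SK model in [1].

## 2. Preliminaries

Throughout, $N$ is large and $C,c>0$ are constants independent of $N$. From Section 4 on, the rate $c$ may depend on a small parameter $\varepsilon$, but $C$ does not.

Under $\mathbb E_*$, $T_w$ is a martingale, and $Y$ has drift $mT_w$ before time $v$ and $T_w$ afterwards. As a function of $Y_w$, $T_w$ has derivative in $[0,1-T_w^2]$. Itô's formula gives
$$\gamma(0)=0,\qquad 0\le\gamma'\le1-\gamma. \tag{2.1}$$
We will also use
$$\frac{d}{db}\Big(\frac1b\log\mathbb Ee^{bF}\Big)=b^{-2}\times\big(\text{relative entropy of the tilt by }e^{bF}\big). \tag{2.2}$$
By Girsanov's formula, the relative entropy of $\mathbb E_*$ accumulated on $[w,v]$ is $\frac{m^2}2\int_w^v\gamma$, and on $[v,w]$ it is $\frac12\int_v^w\gamma$. In particular $m\,\partial_s\Phi(m,q)-\Phi(m,q)=\frac{m^2}2f(q)=0$, so $\partial_s\Phi(m,q)=\mathcal P$.

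For $u\in[0,1]$ write $\Delta_u(x)=\xi(x)-x\xi'(u)+\theta(u)$.

**Lemma 2.** *We have $q>1/2$. The function $\Delta_u$ is nonnegative on $[-u,1]$. If $p$ is even or $u\ge q$, it is nonnegative on $[-1,1]$.*

*Proof.* Since $f(q)=0$ and $\gamma(w)\le\min(w,q)$ on $[0,v]$,
$$qv/p=qv-\theta(q)=\int_0^v(q-\gamma)\ge q^2/2 .$$
So $v\ge pq/2$. Put $S=1-T^2$. Gaussian integration by parts gives
$$\mathbb E_*T^2S\le\mathbb E_*Y_vTS=v\,\mathbb E_*[S^2-(2-m)T^2S]\le v\,\mathbb E_*[S^2-T^2S].$$
As $T^2S=S-S^2$, this yields $\mathbb E_*S^2\ge(1-q)\frac{1+v}{1+2v}$. Now use $\xi''(q)=(p-1)v/q$, the last condition in (H), and the monotonicity of $v(1+v)/(1+2v)$:
$$1>(1-q)\,\frac{p(p-1)}2\,\frac{1+pq/2}{1+pq}.$$
For $p=3$ and $q\le1/2$ the right side is at least $21/20$, so $q>1/2$. For $p\ge4$ we get $1-q<4/(p(p-1))\le1/3$.

Convexity gives $\Delta_u\ge0$ on $[0,1]$, and on $[-1,1]$ for even $p$. Let $p$ be odd. On $[-u,0]$ we have $|\xi(x)|\le|x|\xi'(u)$, so $\Delta_u\ge0$ there. On $[-1,0]$ the function $\Delta_u$ is concave, and
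$$\Delta_u(-1)=\beta^2\big(pu^{p-1}+(p-1)u^p-1\big).$$
This is nonnegative for $u\ge q$. For $p=3$ use $q>1/2$, and for $p\ge5$ use $pq^{p-1}\ge p-4$. ∎

**Nested moments.** Let $X,X'$ be independent centred Gaussian vectors with covariances $\mathsf C,\mathsf C'$. We call $X$ outer and $X'$ inner, and write $\mathbb E'$ for expectation in $X'$. Put
$$\mathcal Z=\sum_{\mathbf x}e^{X_{\mathbf x}+X'_{\mathbf x}},\qquad U=\mathbb E'\mathcal Z^b .$$
Define a law $\widetilde{\mathbb P}$ as follows. Tilt $X$ by $U^{a/b}$. Given $X$, take two independent copies of $X'$, each tilted by $\mathcal Z^b$. Sample $\mathbf x,\mathbf x'$ from the Gibbs measure of the first copy and $\mathbf x''$ from that of the second. If the covariances depend on a parameter, Gaussian integration by parts gives
$$d\log\mathbb EU^{a/b}=\frac a2\,\widetilde{\mathbb E}\Big[d(\mathsf C+\mathsf C')_{\mathbf x\mathbf x}-(1-b)\,d(\mathsf C+\mathsf C')_{\mathbf x\mathbf x'}-(b-a)\,d\mathsf C_{\mathbf x\mathbf x''}\Big]. \tag{2.3}$$

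For an $L$-Lipschitz function $F$ of standard Gaussians, the logarithmic Sobolev inequality bounds (2.2) by $L^2/2$. Together with (2.3) this gives the following.

**Continuity principle.** Suppose the variances are $O(N)$ and $a,b$ lie in a compact subset of $(0,\infty)$. Changing $a,b$ by at most $\delta$, and the covariances by at most $\delta N$, changes $a^{-1}\log\mathbb EU^{a/b}$ by $O(\delta N)$.

## 3. An exponential overlap gap

Let $z$ be a standard Gaussian vector in $\mathbb R^N$. For $t\in[0,1]$ put
$$H_t(\sigma)=\sqrt t\,H(\sigma)+\sqrt{(1-t)v}\;z\cdot\sigma-Nc_t,\qquad Z_t=\sum_\sigma e^{H_t(\sigma)},$$
$$c_t=\tfrac1m\log\mathbb E\big(2\cosh(\sqrt v\,g)\big)^m+\tfrac t2\big(\Delta_q(1)-m\theta(q)\big).$$
Then $c_1=\mathcal P$ and $\mathbb EZ_0^m=1$. By (2.3) and Lemma 2,
$$\tfrac d{dt}\log\mathbb EZ_t^m=-\tfrac N2m(1-m)\,\widetilde{\mathbb E}\Delta_q(R)\le0 .$$
With Jensen's inequality and (1.1), this gives, uniformly in $t$,
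$$e^{-o(N)}\le\mathbb EZ_t^m\le1. \tag{3.1}$$

For $A\subset[-1,1]$ let $Z_t^{(2)}(A)=\sum_{R(\sigma,\tau)\in A}e^{H_t(\sigma)+H_t(\tau)}$. Let $A_\varepsilon$ be the set of points of $[-1,1]$ at distance at least $\varepsilon$ from $\{0,q\}$ if $p$ is odd, or from $\{0,\pm q\}$ if $p$ is even. Put $A_\varepsilon^+=A_\varepsilon\cap[0,1]$.

**Proposition 3.** *For every small $\varepsilon>0$ there is $c>0$ such that*
$$\sup_t\ \mathbb EZ_t^{(2)}(A_\varepsilon^+)^{m/2}\le e^{-cN},\qquad \mathbb EZ_1^{(2)}(A_\varepsilon)^{m/2}\le e^{-cN}.$$

### Coupled systems

Put $a=m/2$. Let $H^1,H^2$ be copies of $H$ with correlation $\varrho\in[0,1]$. For $0\le w\le(1-t)v$, let $z^0,z^1,z^2$ be independent Gaussian vectors with i.i.d. coordinates. The variance is $w$ for $z^0$, and $(1-t)v-w$ for $z^1$ and $z^2$. The fields $z^1,z^2$ are inner, and everything else is outer. Define
$$\mathcal Z(A)=\sum_{R(\sigma,\tau)\in A}\exp\Big(\sqrt tH^1(\sigma)+(z^0+z^1)\cdot\sigma+\sqrt tH^2(\tau)+(z^0+z^2)\cdot\tau-2Nc_t\Big),$$
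$$J(A;t,w,\varrho,b)=N^{-1}\log\mathbb E\big(\mathbb E'\mathcal Z(A)^b\big)^{a/b},\qquad a\le b\le1 .$$
When $w=(1-t)v$ and $\varrho=1$, we have $e^{NJ}=\mathbb EZ_t^{(2)}(A)^{m/2}$ for every $b$. The quantity $e^{NJ}$ is subadditive in $A$, and $R$ takes $N+1$ values. It is therefore enough to bound $J(\{u\};\cdot)$ uniformly in $u$. We need three facts.

*First,* $\mathcal Z(A)\le Z^1Z^2$, the product of the two single partition functions. Cauchy–Schwarz and (3.1) give
$$J(A;t,w,\varrho,m)\le0. \tag{3.2}$$

*Second,* at $t=0$ we may bound the constraint $R=u$ by $e^{\lambda N(R-u)}$, and the sites then decouple. The resulting bound vanishes at $(b,\lambda)=(m,0)$. Expanding it there with (2.2) gives
$$J(\{u\};0,w,1,b)\le a\lambda\big(\gamma(w)-u\big)+a(b-m)\int_w^v\gamma+C\big(\lambda^2+(b-m)^2\big). \tag{3.3}$$

*Third,* let $\mathbf x=(\sigma,\tau)$, $\mathbf x'=(\sigma',\tau')$ and $\mathbf x''$ be sampled from the law $\widetilde{\mathbb P}$ attached to $J(\{u\};t,w,\varrho,b)$. By *cross overlaps* we mean $R(\sigma,\tau')$, $R(\tau,\sigma')$, and the four overlaps between a component of $\mathbf x$ and a component of $\mathbf x''$. Each cross overlap $R$ satisfies
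$$N^{-1}\log\widetilde{\mathbb P}(R\in A)\le\tfrac12J(A;t,w,1,m)-J(\{u\};t,w,\varrho,b)+C\big(|b-m|+1-\varrho\big). \tag{3.4}$$

To prove this, let $\mathcal W$ be the partition function of the pairs $(\mathbf x,\mathbf x')$, or $(\mathbf x,\mathbf x'')$, restricted to $R\in A$. A probability only increases when raised to a power in $(0,1]$. Apply this first to the Gibbs probability, and then to the probability given the outer variables. In the two cases, $e^{NJ(\{u\})}\widetilde{\mathbb P}(R\in A)$ is at most
$$\mathbb E(\mathbb E'\mathcal W^{b/2})^{a/b}\qquad\text{or}\qquad\mathbb E(\mathbb E'\mathcal W^{b})^{a/(2b)} .$$
In the second case $\mathbb E'$ integrates both inner copies. By the continuity principle we may set $(b,\varrho)=(m,1)$, at the cost of the last term in (3.4).

Now drop the constraints defining $\mathbf x,\mathbf x',\mathbf x''$. Then $\mathcal W$ is at most a copy of $\mathcal Z(A)$ times two single partition functions. Put $\mathcal Y=\mathbb E'(Z^1)^m$. Using Cauchy–Schwarz in the first case and independence in the second, both expressions are at most
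$$\mathbb E\big[\mathcal Y^{1/2}(\mathbb E'\mathcal Z(A)^m)^{1/4}\big]\le e^{NJ(A;t,w,1,m)/2}.$$
This proves (3.4).

**Lemma 4 (exponential positivity).** *Let $p$ be odd. For each $x>0$ there is $c>0$ such that $J([-1,-x];t,w,1,m)\le-c$ for all $t,w$.*

*Proof.* The claim is empty for $x>1$. Choose $\eta>1$ with $(1-a)\eta^p=1-a/2$. It suffices to deduce the claim for $x$ from the claim for $\eta x$. Let $c$ be the constant for $\eta x$, and fix $u\le-x$.

At $t=0$, use (3.3) with $b=m$ and a small $\lambda<0$. By continuity, the resulting negative bound persists for $t\le t_0$, for some $t_0>0$.

For $t\ge t_0$, write $J(\varrho)=J(\{u\};t,w,\varrho,m)$. Choose $\delta\in(0,1)$ with $C\delta\le c/8$, where $C$ is the constant in (3.4). Suppose $\varrho\ge1-\delta$ and $J(\varrho)\ge-c/8$. By (3.4), all cross overlaps exceed $-\eta x$ except with exponentially small probability. The $\varrho$-derivative of the covariance of $\mathbf x$ and $\mathbf x'$ is $Nt[\xi(R(\sigma,\tau'))+\xi(R(\tau,\sigma'))]$. Hence (2.3) gives
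$$J'(\varrho)\le at\big[-\xi(x)+(1-a)\xi(\eta x)\big]+o(1)\le-c',\qquad c'=a^2t_0\xi(x)/4 .$$
Since $J(1-\delta)\le0$ by (3.2), we get $J(1)\le-\min(c/8,c'\delta)$. ∎

### Proof of Proposition 3

Negative overlaps at $t=1$ are covered by Lemma 4 when $p$ is odd. When $p$ is even they reduce to positive overlaps by symmetry. So fix $u\in A_\varepsilon^+$ and a target time $t_1$. For $t_1$ below a small $t_0>0$, use (3.3) with $w=v$, where $\gamma(v)=q$, together with continuity. Assume now that $t_1\ge t_0$.

**Case $u<q$.** Take $b=m-\delta$, $\varrho=1$ and $w(t)=(1-t_1)v+(t_1-t)\xi'(u)$ for $t\in[0,t_1]$. Write $J(t)$ for the corresponding value. By (2.3),
$$J'(t)=a\delta\big(\theta(q)-\theta(u)\big)-\mathcal E(t).$$
Here $\mathcal E(t)$ is a combination, with bounded nonnegative coefficients, of $\widetilde{\mathbb E}\Delta_q(R(\sigma,\sigma'))$, $\widetilde{\mathbb E}\Delta_q(R(\tau,\tau'))$, and $\widetilde{\mathbb E}\Delta_u(R)$ for the six cross overlaps.

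Put $\bar J(t)=J(t)-a\delta t(\theta(q)-\theta(u))$. By (3.3),
$$\bar J(0)\le j_0:=-a\delta\int_{w(0)}^v\gamma+C\delta^2 .$$
For even $p$ we have $\mathcal E\ge0$. For odd $p$, suppose $\bar J(t)\ge j_0$, so that $J(t)\ge-C\delta$. If $\delta$ is small, (3.4) and Lemma 4 show that all cross overlaps exceed $-\varepsilon\ge-u$ except with exponentially small probability. Lemma 2 then gives $\mathcal E(t)\ge-o(1)$. For either parity, $\bar J(t_1)\le j_0+o(1)$.

Since $\gamma$ is nondecreasing, $\int_{w(0)}^v\gamma\ge t_1\int_u^q\gamma(\xi'(x))\xi''(x)\,dx$. Using $\theta'(x)=x\xi''(x)$ and $f(q)=0$, we obtain
$$J(t_1)\le a\delta t_1f(u)+C\delta^2+o(1). \tag{3.5}$$

**Case $u>q$.** Modify the coupled system. Let $z^0$ have variance $(1-t)v$, and let $z^1=z^2$ have variance $(t_1-t)(\xi'(u)-v)$. Take $\varrho=1$ and $b=(1+\delta)/2$. The error terms in (2.3) now involve only $\Delta_q$ and $\Delta_u$, which are nonnegative on $[-1,1]$. Hence
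$$J'(t)\le-a(\xi'(u)-v)-a\delta\big(\theta(u)-\theta(q)\big).$$
At $t=0$, drop the constraint and use (2.2). With $w_1=v+t_1(\xi'(u)-v)$,
$$J(0)\le a(w_1-v)+a\delta\int_v^{w_1}\gamma+C\delta^2 .$$
Monotonicity of $\gamma$ again gives (3.5).

By (H), $f$ is bounded above by a negative constant on $A_\varepsilon^+$. Taking $\delta$ small in (3.5) completes the proof. ∎

## 4. The rooted measure and its total mass

Fix $q_0\in(1/2,q)$ and let $B(\sigma)=\{\tau:R(\sigma,\tau)\ge q_0\}$. From now on $\varepsilon<\min(2q_0-1,\,q-q_0)$. The triangle inequality for the Hamming distance gives
$$\sigma'\in B(\sigma),\ \ \tau\in B(\sigma')\setminus B(\sigma)\quad\Longrightarrow\quad R(\sigma,\tau)\in[2q_0-1,q_0)\subset A_\varepsilon^+. \tag{4.1}$$

Write $\mathbb E_{s,x}$ for $\mathbb E_*$ with parameters $(s,x)$. Gaussian integration by parts gives
$$\partial_x\Phi=\tfrac12s(1-s)\xi''(x)\big(x-\mathbb E_{s,x}T^2\big),\qquad \partial_x\mathbb E_{m,x}T^2\big|_{x=q}=\xi''(q)c_L .$$
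Since $\lambda_L>0$, the equation $q_s=\mathbb E_{s,q_s}T^2$ has a smooth solution near $s=m$ with $q_m=q$. At $(m,q)$ we have $\Phi_{ss}-\Phi_{sx}^2/\Phi_{xx}=\varsigma^2$. Hence
$$\Phi(s,q_s)=s\mathcal P+\tfrac12\varsigma^2(s-m)^2+O(|s-m|^3). \tag{4.2}$$

**Proposition 5.** *For every sequence $s=s_N\to m$,*
$$\mathbb E\sum_\sigma e^{H(\sigma)}\Big(\sum_{\tau\in B(\sigma)}e^{H(\tau)}\Big)^{s-1}=(K+o(1))\,e^{N\Phi(s,q_s)} .$$

*Proof.* In this proof, $H_t$, $v$, $r$ and the $c_j$ are defined with $(s,q_s)$ in place of $(m,q)$, and we write $q$ for $q_s$. By the continuity principle, uniformly in $t$,
$$\mathbb EZ_t^s=e^{o(N)},\qquad\mathbb EZ_t^{(2)}(A_\varepsilon^+)^{s/2}\le e^{-cN}. \tag{4.3}$$
Let $Z_t(\sigma)=\sum_{B(\sigma)}e^{H_t}$ and $\Xi=\log(Z_t/Z_t(\sigma))\ge0$. Let $G$ be the Gibbs measure of $H_t$, and put $G_\sigma=G(\cdot\mid B(\sigma))$. For $0\le\eta\le1-s$, define
$$M(t,\eta)=\mathbb E\sum_\sigma e^{H_t(\sigma)}Z_t(\sigma)^{-\eta}Z_t^{-(1-s-\eta)} .$$
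Let $Q=Q_{t,\eta}$ be the corresponding probability law of the disorder and the *root* $\sigma$. Then
$$M(t,0)=\mathbb EZ_t^s\le M(t,\eta),\qquad \frac{dQ_{t,\eta}}{dQ_{t,0}}=e^{\eta\Xi}\,\frac{M(t,0)}{M(t,\eta)} .$$
We must show that $M(1,1-s)\to K$.

**Step 1: concentration.** Logarithms of partition functions are convex in the disorder. So, given $\sigma$, the law $Q$ has a log-concave density with respect to the standard Gaussian measure. By the Bakry–Émery criterion it satisfies the Gaussian Poincaré and concentration inequalities [11].

Let $F$ be one of $H_t(\sigma)$, $\log Z_t(\sigma)$, $\Xi$. Each is $C\sqrt N$-Lipschitz. Its conditional law does not depend on $\sigma$, because spin flips can be absorbed in sign changes of the disorder. Hence
$$\operatorname{Var}_QF\le CN,\qquad Q(|F-\mathbb E_QF|>\delta N)\le2e^{-\delta^2N/C}. \tag{4.4}$$

**Step 2: an a priori estimate.** Under $Q_{0,0}$, the overlap of two Gibbs samples is an average of i.i.d. signs of mean $q$. Hoeffding's inequality gives
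$$\mathbb E_{Q_{0,0}}(1-e^{-\Xi})\le e^{-cN}. \tag{4.5}$$
Suppose that $t=0$ or $\eta=1-s$, and that for some fixed $\delta\in(0,1)$,
$$\log M(t,\eta)\le\delta^2N. \tag{4.6}$$
Then $Q(\Xi\le C\delta^2N)\ge e^{-3\delta^2N}$. For $t=0$ this follows from (4.5) and $Q\ge e^{-\delta^2N}Q_{0,0}$. For $\eta=1-s$ it follows from $\mathbb E_Qe^{-(1-s)\Xi}=M(t,0)/M(t,\eta)\ge e^{-2\delta^2N}$.

Comparing with (4.4) gives $\mathbb E_Q\Xi\le C\delta N$. After enlarging $C$,
$$Q(\Xi>C\delta N)\le2e^{-\delta^2N}. \tag{4.7}$$
On the complementary event,
$$Q\le e^{C\delta N}Q_{t,0},\qquad G_\sigma\le e^{C\delta N}G. \tag{4.8}$$

**Step 3: the value at $t=0$.** Take $\delta$ small. As long as (4.6) holds, (4.5), (4.7) and (4.8) show that $\mathbb E_Q(1-e^{-\Xi})$ is exponentially small. Also $\mathbb E_Q\Xi^2\le CN^2$. Hence $\partial_\eta\log M(0,\eta)=\mathbb E_Q\Xi=o(1)$. Since $M(0,0)=1$, condition (4.6) never fails at $t=0$, and $M(0,1-s)\to1$.

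**Step 4: replicas.** From now on $\eta=1-s$ and $M(t)=M(t,1-s)$. Let $\sigma^1=\sigma$ be the root, and let $\sigma^2,\sigma^3,\dots$ be i.i.d. samples from $G_\sigma$. Write $\nu$ for their joint law under $Q$. For $n$ replicas it has density
$$M(t)^{-1}Z_t(\sigma^1)^{s-n}\prod_{l\le n}e^{H_t(\sigma^l)}\mathbf 1\{\sigma^l\in B(\sigma^1)\}. \tag{4.9}$$
Let $\pi(\sigma)=\min\big(1,\ G(R(\sigma,\cdot)\in A_\varepsilon^+)/G(B(\sigma))\big)$.

Under $Q_{t,0}$ the root is a Gibbs sample, and (4.3) gives $\mathbb E_{Q_{t,0}}G^{\otimes2}(R\in A_\varepsilon^+)\le e^{-cN}$. By (4.7) and (4.8), for each $\varepsilon$ there is $\delta(\varepsilon)>0$ such that (4.6) with $\delta=\delta(\varepsilon)$ implies
$$\nu(R_{12}\in A_\varepsilon^+)+\nu(R_{23}\in A_\varepsilon^+)+\mathbb E_Q\pi(\sigma)\le e^{-cN}. \tag{4.10}$$
Assume this for now. All overlaps under $\nu$ are at least $2q_0-1$. So they are within $2\varepsilon$ of $q$, up to exponentially small probability. Two more consequences will be used.

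First, the replicas are exchangeable up to an exponentially small error in total variation. In (4.9), require $R_{ll'}\ge q_0$ for all pairs, and replace $Z_t(\sigma^1)$ by the partition function of $\bigcup_lB(\sigma^l)$. This gives a symmetric measure dominated by $\nu$. By (4.1) and (4.10), its mass is $1-O(e^{-cN})$.

Second, let $R^-$ denote the overlap with its $N$-th term removed. Replacing $B(\sigma^1)$ throughout (4.9) by $\{\tau:R^-(\sigma^1,\tau)\ge q_0-1/N\}$ also causes an exponentially small error. Indeed, the new ball contains the old one, and the added points have overlap with $\sigma^1$ in $A_\varepsilon^+$.

**Step 5: the cavity equation.** Write $H_t=H^{\rm e}+H^{\rm o}$ for the even and odd parts in $\sigma_N$. They are independent, and
$$\mathbb EH^{\rm o}(\sigma)H^{\rm o}(\tau)=\sigma_N\tau_N\,\hat\xi(R^-),\qquad\hat\xi(x)=t\xi'(x)+(1-t)v+O(N^{-2}). \tag{4.11}$$
For $x\in[0,1]$, let $\nu_x$ be the measure (4.9) with the modified ball, the same factor $M(t)^{-1}$, and the Hamiltonian
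$$H^{\rm e}+\sqrt x\,H^{\rm o}+\sqrt{(1-x)v}\;g\,\sigma_N-\tfrac x2\big(\hat\xi(1-1/N)-v\big).$$
Put $\epsilon_l=\sigma_N^l$ and $e_{ll'}=\epsilon_l\epsilon_{l'}(\hat\xi(R^-_{ll'})-v)$. For a function $F$ of $n$ replicas, integration by parts gives $\frac d{dx}\nu_x(F)=\nu_x(F\mathcal S_n)$, where
$$\mathcal S_n=\sum_{l<l'\le n}e_{ll'}+(s-n)\sum_{l\le n}e_{l,n+1}+\frac{(s-n)(s-n-1)}2\,e_{n+1,n+2}.$$
Since $\mathcal S_n$ is bounded, $\nu_x(F)\le C\nu_1(F)$ for $F\ge0$.

Under $\nu_0$ the last spins are independent of the other spins. The mean of $\epsilon_1\epsilon_2-q$ is zero. The mean of $(\epsilon_1\epsilon_2-q)\epsilon_l\epsilon_{l'}$ is
$$\mathbf c_2=1-q^2,\qquad\mathbf c_1=q-q^2,\qquad\text{or}\qquad\mathbf c_0=r-q^2,$$
according to the size of $\{1,2\}\cap\{l,l'\}$.

Put $\bar R=R-q$ and $\mathfrak e=\nu|\bar R_{12}|^3+N^{-3/2}$. Let
$$\mathbf u_2=\nu(\bar R_{12}^2),\qquad\mathbf u_1=\nu(\bar R_{12}\bar R_{13}),\qquad\mathbf u_0=\nu(\bar R_{12}\bar R_{34}).$$
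For $l<l'\le4$, symmetry between sites gives
$$\nu(\bar R_{12}\bar R_{ll'})=N^{-1}\nu\big((\epsilon_1\epsilon_2-q)\epsilon_l\epsilon_{l'}\big)+\nu\big((\epsilon_1\epsilon_2-q)(R^-_{ll'}-q)\big).$$
Replace $\nu$ by $\nu_1$ and expand at $x=0$, to order zero in the first term and to order one in the second. Use
$$e_{ll'}=t\xi''(q)\,\epsilon_l\epsilon_{l'}(R^-_{ll'}-q)+O(\bar R_{ll'}^2+N^{-2}),$$
and then return from $\nu_0$ to $\nu$ in the quadratic terms. By Hölder's inequality, exchangeability and $\nu_x\le C\nu_1$, every remainder is $O(\mathfrak e)$. The result is
$$\mathbf u=\mathbf c/N+t\xi''(q)\,\mathbf c*\mathbf u+O(\mathfrak e). \tag{4.12}$$

Here $*$ is a bilinear product on triples, whose coefficients come from $\mathcal S_4$ and are polynomials in $s$. For an integer $s\ge6$, it is the product of matrices indexed by the two-element subsets of $\{1,\dots,s\}$, with entries depending on the size of the intersection. Such matrices are simultaneously diagonalisable. Their eigenvalues are
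$$\mathbf u_L=\mathbf u_2+2(s-2)\mathbf u_1+\tfrac{(s-2)(s-3)}2\mathbf u_0,$$
$$\mathbf u_A=\mathbf u_2+(s-4)\mathbf u_1-(s-3)\mathbf u_0,\qquad\mathbf u_R=\mathbf u_2-2\mathbf u_1+\mathbf u_0,$$
with multiplicities $n_L=1$, $n_A=s-1$ and $n_R=s(s-3)/2$.

The identities $(\mathbf c*\mathbf u)_j=\mathbf c_j\mathbf u_j$ and $\sum_jn_j\mathbf u_j=\frac{s(s-1)}2\mathbf u_2$ are polynomial in $s$, so they hold for all real $s$. Substitution shows that $\mathbf c_j=c_j$ for $j\in\{L,A,R\}$. By (H), $1-t\xi''(q)c_j$ is bounded below uniformly in $t$. Therefore
$$\frac{s(s-1)}2\,\nu(\bar R_{12}^2)=\frac1N\sum_j\frac{n_jc_j}{1-t\xi''(q)c_j}+O(\mathfrak e). \tag{4.13}$$
By (4.10), $\nu|\bar R_{12}|^3\le2\varepsilon\,\nu(\bar R_{12}^2)+Ce^{-cN}$. For one fixed, sufficiently small $\varepsilon$, (4.13) thus gives
$$\nu(\bar R_{12}^2)\le C/N. \tag{4.14}$$

**Step 6: integration in $t$.** Integration by parts gives
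$$\frac d{dt}\log M(t)=\frac N2(s-1)\big[2\nu(\Delta_q(R_{12}))+(s-2)\nu(\Delta_q(R_{23}))\big].$$
Since $\Delta_q(R)=\frac12\xi''(q)\bar R^2+O(|\bar R|^3)$, exchangeability and (4.13) turn this into
$$\frac d{dt}\log M(t)=\frac12\sum_j\frac{n_j\xi''(q)c_j}{1-t\xi''(q)c_j}+O(N\mathfrak e).$$
By (4.14), the right side is bounded as long as (4.6) holds with the fixed $\delta(\varepsilon)$. By Step 3, (4.6) therefore never fails, and $\log M(t)=O(1)$ on $[0,1]$.

Consequently (4.6) holds for every $\delta$, and (4.10) holds for every $\varepsilon$. So $N\mathfrak e\to0$ uniformly in $t$. Integrating gives $\log M(1)\to-\frac12\sum_jn_j\log\lambda_j=\log K$. ∎

## 5. A local limit theorem

From now on $s=m$, $t=1$ and $Q=Q_{1,1-m}$. Put
$$\mu(E)=\sum_{\sigma\in E}e^{H(\sigma)-b_N},\qquad y=y(\sigma)=\log\mu(B(\sigma)).$$
For $h:\mathbb R\to[0,\infty)$, define a random measure on $\Sigma_N$ and its total mass by
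$$W_h(\sigma)=G_\sigma(\{\sigma\})\,h(y(\sigma)),\qquad X_h=\sum_\sigma W_h(\sigma).$$
By Proposition 5 there is a sequence $K_N\to K$ such that, for functions $\Psi(H,\sigma)$,
$$\mathbb E\sum_\sigma W_h(\sigma)\Psi=K_N\sqrt N\;\mathbb E_Q\big[h(y)e^{-my}\Psi\big]. \tag{5.1}$$

Proposition 5 with $s=m+\lambda/\sqrt N$, together with (4.2), gives $\mathbb E_Qe^{\lambda y/\sqrt N}\to e^{\varsigma^2\lambda^2/2}$ for all real $\lambda$. Thus $\varsigma^2\ge0$, and
$$y/\sqrt N\to\mathcal N(0,\varsigma^2)\quad\text{in law under }Q. \tag{5.2}$$

Let $\partial_\sigma$ be the derivative with respect to $H$ in the direction $\xi(R(\sigma,\cdot))$. Put
$$d=d(\sigma)=\partial_\sigma y(\sigma)=G_\sigma\big(\xi(R(\sigma,\cdot))\big)\ge\xi(q_0),\qquad D=\frac{H(\sigma)}N-\xi(1)+(1-m)d .$$
Gaussian integration by parts in $H(\sigma)$ gives
$$\mathbb E_Q[\partial_\sigma\Psi]=\mathbb E_Q[D\Psi]. \tag{5.3}$$
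In particular $\mathbb E_QD=0$. By (4.14) and (4.4),
$$\mathbb E_Q(d-\xi(q))^2+\mathbb E_QD^2\le C/N. \tag{5.4}$$

Write $\chi(x)=\frac12e^{-|x|}$.

**Proposition 6.** *Under $Q$, the variable $y$ has a density bounded by $C/\sqrt N$. Consequently $\varsigma>0$ and*
$$\mathbb EX_h\le C\int h(y)e^{-my}\,dy. \tag{5.5}$$
*If $\psi\in L^1(\mathbb R)$ and $x_N=o(\sqrt N)$, then $K_N\sqrt N\,\mathbb E_Q\psi(y-x_N)\to\kappa\int\psi$.*

*Proof.* Let $\psi\ge0$ be continuous with compact support. Apply (5.3) to $\Psi=\int_{-\infty}^y\psi$. By (5.4),
$$\xi(q_0)\,\mathbb E_Q\psi(y)\le CN^{-1/2}\textstyle\int\psi .$$
This is the density bound. It implies $\varsigma>0$ by (5.2), and (5.5) by (5.1). It also reduces the last claim to such $\psi$, which we normalise by $\int\psi=1$.

Fix $\eta>0$. Let $F$ vanish at $\pm\infty$ and satisfy
$$F'(x_N+x)=\psi(x)-\frac1{\eta\sqrt N}\,\chi\Big(\frac x{\eta\sqrt N}\Big).$$
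The density bound gives $\mathbb E_QF(y)^2\le C\eta$ and $\mathbb E_QF'(y)^2\le CN^{-1/2}$. By (5.3), (5.4) and Cauchy–Schwarz,
$$\sqrt N\,\xi(q)\,|\mathbb E_QF'(y)|\le C\sqrt\eta+CN^{-1/4}.$$
By (5.2), every limit point of $\sqrt N\,\mathbb E_Q\psi(y-x_N)$ is therefore within $C\sqrt\eta$ of $\mathbb E[\eta^{-1}\chi(\varsigma g/\eta)]$. As $\eta\to0$, this tends to $1/(\varsigma\sqrt{2\pi})$. ∎

## 6. Pure states

Call an event *rare* if its probability is at most $e^{-cN}$ for some $c>0$.

By (4.4), (4.7) and (5.2), for every $\delta>0$ the event $\{|y|\le\delta N,\ \Xi\le\delta N\}$ has a $Q$-rare complement. When $Q$ is restricted to this event, its $H$-marginal has density at most $Ce^{3\delta N}$ with respect to $\mathbb P$. Hence
$$\text{every }\mathbb P\text{-rare event depending on }H\text{ is }Q\text{-rare.} \tag{6.1}$$

**Lemma 7.** *For each small $\varepsilon$ there is a random family of disjoint sets $S_\alpha$, symmetric under $\sigma\mapsto-\sigma$ when $p$ is even, which satisfies (1.2) and*
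$$\mu(B(\sigma)\triangle S_\alpha)\le e^{-cN}\mu(S_\alpha)\qquad\text{for all }\sigma\in S_\alpha. \tag{6.2}$$
*Outside a rare event, $\mu(\Sigma_N\setminus\bigcup S_\alpha)\le e^{-cN}$. The event $\{\sigma\notin\bigcup S_\alpha\}$ is $Q$-rare.*

*Proof.* Let $\zeta=e^{-c_0N}$ with $c_0>0$ small. By Proposition 3, (3.1) and Markov's inequality, outside a rare event,
$$\mu^{\otimes2}(R\in A_\varepsilon)\le\zeta^8,\qquad\mu(\Sigma_N)\le\zeta^{-1}.$$
On the rare event, take the empty family.

Call $\sigma$ *regular* if $\mu(R(\sigma,\cdot)\in A_\varepsilon)\le\zeta^4$. The irregular points have total mass at most $\zeta^4$. Choose a maximal family of regular points $\sigma_\alpha$ with $\mu(B(\sigma_\alpha))\ge\zeta$ such that the sets
$$S_\alpha=\{\text{regular points of }B(\sigma_\alpha)\}$$
are disjoint. For even $p$, choose the points in opposite pairs. This is possible because $\mu$ is symmetric and $B(\sigma)\cap B(-\sigma)=\emptyset$. Each $S_\alpha$ has mass at least $\zeta/2$, so there are at most $2\zeta^{-2}$ of them.

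For $\sigma\in S_\alpha$, (4.1) gives $\mu(B(\sigma)\triangle S_\alpha)\le3\zeta^4$. This proves (6.2). Also $G_\alpha\otimes G_{\alpha'}(R\in A_\varepsilon)\le4\zeta^6$. An overlap $R(\sigma,\tau)\notin A_\varepsilon$ is within $\varepsilon$ of $q$ exactly when $\tau\in B(\sigma)$, and similarly for $-q$ when $p$ is even. Together these facts give (1.2).

Let $\sigma\notin\bigcup S_\alpha$ be regular with $\mu(B(\sigma))\ge\zeta$. By maximality $B(\sigma)$ meets some $S_\alpha$, so $R(\sigma,\sigma_\alpha)\in A_\varepsilon$ by (4.1). Such points have total mass at most $2\zeta^2$. The points with $\mu(B(\sigma))<\zeta$ have expected mass at most $C\zeta^{1-m}$, by (5.5) with $h(y)=e^y\mathbf 1\{y<\log\zeta\}$. This bounds the uncovered mass.

Finally, on the event that the uncovered mass is at most $e^{-cN}$, the uncovered roots with $y\ge-\delta N$ have $Q$-mass at most $Ce^{(\delta-c)N}$. Take $\delta<c$ and use (6.1). ∎

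Call a positive, locally Lipschitz function $h$, possibly depending on $N$, *admissible* if $|h'|\le Ch$ and $h(y)\le Ce^{my}$. With $y_\alpha=\log\mu(S_\alpha)$, put
$$W_h^\circ=\sum_\alpha h(y_\alpha)G_\alpha,\qquad W_h'=\sum_\sigma W_h(\sigma)G_\sigma .$$
Let $\|\cdot\|$ be the $\ell^1$ norm. For $\sigma\in S_\alpha$, (6.2) gives
$$y(\sigma)=y_\alpha+O(e^{-cN}),\qquad\|G_\sigma-G_\alpha\|=O(e^{-cN}),\qquad W_h(\sigma)=W_h^\circ(\sigma)\big(1+O(e^{-cN})\big).$$
By (5.1) and Lemma 7, the uncovered points have exponentially small expected $W_h$-mass. Thus
$$W_h^\circ\le2W_h,\qquad\mathbb E\|W_h-W_h^\circ\|+\mathbb E\|W_h'-W_h^\circ\|\le e^{-cN}. \tag{6.3}$$

## 7. The Poisson limit

**Lemma 8 (decorrelation).** *Let $h$ be admissible with $\int he^{-my}dy\le C$, and put $\mathfrak d=\int h^2e^{-my}dy$. Write $W=W_h$, $X=X_h$ and*
$$[\![F]\!]=\mathbb E\,\frac{(W\otimes W)(F)}{1+X}.$$
*Then $[\![R^2]\!]\le C(N^{-1}+\mathfrak d)$ and $\operatorname{Var}\sqrt{1+X}\le CN\mathfrak d+o(1)$.*

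*Proof.* By (6.3), (1.2) and (5.5),
$$[\![\mathbf 1\{|R|\ge\varepsilon\}]\!]\le2\,\mathbb E\sum_\alpha h(y_\alpha)^2+e^{-cN}\le C\mathfrak d+e^{-cN}.$$
Hence, for every small $\varepsilon$,
$$[\![|R|^3]\!]\le\varepsilon[\![R^2]\!]+C\mathfrak d+e^{-cN}. \tag{7.1}$$

By symmetry between sites, $[\![R^2]\!]=[\![1]\!]/N+\mathbb E|V|^2$, where
$$V=\frac1{\sqrt{N(1+X)}}\sum_\sigma W(\sigma)\,\sigma_N\,(\sigma_1,\dots,\sigma_{N-1}).$$
Replacing $H^{\rm o}$ by $-H^{\rm o}$ flips the last spin. This fixes $X$ and sends $V$ to $-V$. So $V$ has mean zero given $H^{\rm e}$, and we may apply the Gaussian Poincaré inequality in $H^{\rm o}$.

By (4.11) and $p\ge3$, the covariance of $H^{\rm o}$ is $O(R^2+N^{-2})$. Admissibility gives
$$\Big|\frac{\partial}{\partial H(\sigma')}\log\frac{W(\sigma)}{\sqrt{1+X}}\Big|\le C\,\Pi_\sigma(\sigma'),\qquad\Pi_\sigma=\delta_\sigma+G_\sigma+\frac{W+W'_h}{1+X}.$$
Therefore
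$$\mathbb E|V|^2\le C\,\mathbb E\sum_{\sigma,\tau,\sigma',\tau'}\frac{W(\sigma)W(\tau)}{1+X}\,\Pi_\sigma(\sigma')\Pi_\tau(\tau')\big(|R(\sigma,\tau)|+N^{-1}\big)\big(R(\sigma',\tau')^2+N^{-2}\big).$$
The product of the last two factors is at most $C(|R(\sigma,\tau)|^3+|R(\sigma',\tau')|^3+N^{-3})$. Moreover $\|\Pi_\sigma\|\le4$ and $\sum_\sigma W(\sigma)\Pi_\sigma\le2(W+W_h')$. By (6.3) we may replace $W'_h$ by $W$ at exponentially small cost. This gives
$$[\![R^2]\!]\le C/N+C[\![|R|^3]\!].$$
Inserting (7.1) with a small fixed $\varepsilon$ proves the first claim.

The Poincaré inequality in all of $H$ gives, in the same way,
$$\operatorname{Var}\sqrt{1+X}\le CN[\![|R|^3]\!]+o(1)\le C\varepsilon+CN\mathfrak d+o(1).$$
Since $\varepsilon$ is arbitrary, the second claim follows. ∎

Let $\ell=N^{1/4}$. We apply the lemma to
$$h_1(y)=e^{my}\chi(y+\ell),\qquad h_2(y)=\ell^{-1}e^{my}e^{-\operatorname{dist}(y,[-\ell,0])}.$$
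For $h_1$ we have $\mathfrak d\le Ce^{-m\ell}$, and $\mathbb EX_{h_1}\to\kappa$ by Proposition 6. Thus $\operatorname{Var}\sqrt{1+X_{h_1}}\to0$, and so
$$\mathbb E|X_{h_1}-\kappa|\to0. \tag{7.2}$$
For $h_2$ we have $\mathfrak d\le C\ell^{-2}$. Cauchy–Schwarz gives
$$\mathbb E\sqrt{(W_{h_2}\otimes W_{h_2})(R^2)}\le C/\ell. \tag{7.3}$$

Statement (7.2) is a law of large numbers for the many states at depth $\ell$ below the top. The next proof transports it to the top states.

**Proposition 9.** *Let $\varphi>0$ be a $C^2$ function with $|\varphi'|+|\varphi''|\le C\varphi$ and $\varphi(y)\le Ce^{-2|y|}$. Then*
$$\mathbb Ee^{-X_\varphi}\to\exp\Big(-\frac\kappa k\int(1-e^{-k\varphi(y)})\,e^{-my}dy\Big).$$

*Proof.* Write $L=X_\varphi$ and fix $\lambda\in(0,1]$. Put
$$\Psi=e^{-\lambda L+\lambda k\varphi(y(\sigma))},\qquad\psi(y)=\varphi(y)e^{-\lambda k\varphi(y)-my},\qquad I(\lambda)=\int\psi .$$
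By (5.1), $\mathbb E[Le^{-\lambda L}]=K_N\sqrt N\,\mathbb E_Q[\psi(y)\Psi]$. Let
$$F(y)=\int_{-\infty}^y\big(\psi(x)-I(\lambda)\chi(x+\ell)\big)\,dx,\qquad\text{so that}\quad|F(y)|\le Ce^{-\operatorname{dist}(y,[-\ell,0])}.$$
We claim that
$$\sqrt N\,\mathbb E_Q[F'(y)\Psi]\to0. \tag{7.4}$$

Applying (5.3) to $F(y)\Psi$ gives
$$\xi(q)\,\mathbb E_Q[F'\Psi]=\mathbb E_Q[(\xi(q)-d)F'\Psi]+\mathbb E_Q[DF\Psi]-\mathbb E_Q[F\,\partial_\sigma\Psi].$$
The function $\Psi$ is bounded, and $\mathbb E_Q(F^2+F'^2)\le C\ell/\sqrt N\to0$. By (5.4), the first two terms on the right are $o(N^{-1/2})$. For the third, (5.1) gives
$$\sqrt N\,\mathbb E_Q|F\,\partial_\sigma\Psi|\le C\ell\;\mathbb E\sum_\sigma W_{h_2}(\sigma)\,\lambda e^{-\lambda L}\,\big|\partial_\sigma L-k\varphi'(y(\sigma))d(\sigma)\big|. \tag{7.5}$$

Regard the gradient of $L$ in $H$ as a signed measure on $\Sigma_N$:
$$\nabla L=W_\varphi-W'_\varphi+\sum_\tau G_\tau(\{\tau\})\,\varphi'(y(\tau))\,G_\tau .$$
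As in (6.3), the norm $\|\nabla L-\sum_{\alpha}\varphi'(y_\alpha)G_\alpha\|$ has exponentially small mean, and it is at most $CL$. After multiplication by $\lambda e^{-\lambda L}$ it is bounded, so by (6.1) this product also has exponentially small $Q$-mean. Up to $o(1)$, we may therefore restrict (7.5) to $\sigma\in\bigcup S_\alpha$ and replace $\partial_\sigma L$ by
$$\sum_{\alpha'}\varphi'(y_{\alpha'})\,G_{\alpha'}\big(\xi(R(\sigma,\cdot))\big).$$

Let $\sigma\in S_\alpha$. The term $\alpha'=\alpha$, together with the opposite state when $p$ is even, cancels $k\varphi'(y(\sigma))d(\sigma)$ up to $O(e^{-cN})$. For every other $\alpha'$, (1.2) gives
$$G_\alpha\otimes G_{\alpha'}(|\xi(R)|)\le C\varepsilon\,G_\alpha\otimes G_{\alpha'}(R^2)+Ce^{-cN}.$$
So (7.5) is at most
$$C\ell\varepsilon\;\mathbb E\big[\lambda e^{-\lambda L}(W_{h_2}\otimes W_\varphi)(R^2)\big]+o(1).$$
The kernel $R^2$ is positive semidefinite and at most $1$. Hence
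$$(W_{h_2}\otimes W_\varphi)(R^2)\le L\sqrt{(W_{h_2}\otimes W_{h_2})(R^2)} .$$
By (7.3) and $\lambda Le^{-\lambda L}\le1$, the left side of (7.5) is at most $C\varepsilon+o(1)$. It does not depend on $\varepsilon$, so it tends to zero. This proves (7.4).

By (7.4) and (5.1),
$$\mathbb E[Le^{-\lambda L}]=I(\lambda)\,\mathbb E\sum_\sigma W_{h_1}(\sigma)\Psi+o(1).$$
Replacing $\Psi$ by $e^{-\lambda L}$ costs at most $C\int\chi(y+\ell)\varphi(y)\,dy=o(1)$. Then (7.2) gives
$$-\frac d{d\lambda}\mathbb Ee^{-\lambda L}=\kappa I(\lambda)\,\mathbb Ee^{-\lambda L}+o(1).$$
The error is bounded uniformly in $\lambda$ by (5.5). Integrating gives $\mathbb Ee^{-L}\to\exp(-\kappa\int_0^1I(\lambda)\,d\lambda)$, which is the stated limit. ∎

## 8. Proof of Theorem 1

Take the sets of Lemma 7. By (6.3), Proposition 9 also holds for $\sum_\alpha\varphi(y_\alpha)$ in place of $X_\varphi$. Given a nonnegative $\varphi_0\in C_c^2(\mathbb R)$, apply it to $\varphi_0(y)+\eta/\cosh(2y)$ and let $\eta\to0$, using (5.5). The Laplace functionals converge. Thus $\sum_\alpha\delta_{y_\alpha}$ converges to $k\sum_i\delta_{x_i}$, where $(x_i)$ is a Poisson process of intensity $(\kappa/k)e^{-mx}dx$.

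By (6.2) and (5.5), for every real $x$,
$$\mathbb E\,\#\{\alpha:y_\alpha>x\}\le Ce^{-mx},\qquad\mathbb E\sum_\alpha e^{y_\alpha}\mathbf 1\{y_\alpha\le x\}\le Ce^{(1-m)x}. \tag{8.1}$$
By Lemma 7, $\hat Z:=e^{-b_N}Z_N$ equals $\sum_\alpha e^{y_\alpha}+O(e^{-cN})$ outside a rare event. Hence $\hat Z$ converges to $k\sum_ie^{x_i}$, jointly with the point process. The Laplace transform of this limit is
$$\exp\Big(-\frac\kappa k\int(1-e^{-\lambda ke^x})e^{-mx}dx\Big)=e^{-c_*\lambda^m}.$$
This proves (a).

The ranked weights $e^{x_i}/\sum_je^{x_j}$ have law $\mathrm{PD}(m,0)$. By (1.1) and Gaussian concentration, $\{\hat Z<e^{-\delta N}\}$ is rare for each $\delta>0$. So the uncovered set has exponentially small Gibbs measure outside a rare event. This proves (c).

For (b) we need uniform integrability.

*Upper tail.* For $x\ge1$, (8.1) gives $\mathbb P(\hat Z>e^x)\le Ce^{-mx}+e^{-cN}$, and (3.1) gives $\mathbb P(\hat Z>e^x)\le\sqrt Ne^{-mx}$. Together they give $\mathbb P(\hat Z>e^x)\le C_\lambda e^{-\lambda x}$ for every $\lambda\in(0,m)$.

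*Lower tail.* We use convexity, in the spirit of [15]. Since $\log\hat Z$ is convex in the couplings, Prékopa's theorem shows that $x\mapsto\log\mathbb P(\log\hat Z\le x)$ is concave. By (a) it converges pointwise. The limit decreases faster than linearly as $x\to-\infty$, because
$$\mathbb P(\mathsf S\le\delta)\le e\,\mathbb Ee^{-\mathsf S/\delta}=e^{1-\delta^{-m}}.$$
By concavity, for each $\Lambda>0$ we have $\mathbb P(\log\hat Z\le-x)\le C_\Lambda e^{-\Lambda x}$ for all $x\ge0$ and all large $N$.

Thus all moments of $\hat Z$ of order $\lambda<m$ converge, as do all moments of $\log\hat Z$. The formula $\mathbb E\mathsf S^\lambda=\Gamma(1-\lambda/m)/\Gamma(1-\lambda)$ gives (b). ∎

## 9. Condition (H) for large p

**Proposition 10.** *Fix $\beta>\sqrt{2\log2}$. Then (H) holds for all sufficiently large $p$.*

*Proof.* Let $m$ range over a compact subinterval of $(0,1)$ containing $m_0=\sqrt{2\log2}/\beta$ in its interior. We use the inequalities
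$$(2\cosh x)^{m-1}e^{-x}\le e^{-mx},\qquad e^{mx}\le(2\cosh x)^m\le e^{mx}+e^{-mx}.$$
For $w\le v$ they give $1-|T_w|\le2e^{-2m|Y_w|}$. They also bound the density of $Y_w$ under $\mathbb E_*$, relative to its Gaussian law, by $2e^{m|Y_w|-m^2w/2}$. Hence
$$1-\gamma(w)\le8e^{-m^2w/2}\qquad(w\le v). \tag{9.1}$$

By (9.1), the map $x\mapsto\mathbb E_{m,x}T^2$ sends $[1-p^{-2},1]$ into itself. Its derivative is $O(\xi''(1)(1-\mathbb E_{m,x}T^2))=o(1)$. It therefore has a unique fixed point $q=q(m)$, which is continuous in $m$, and $1-q$ is exponentially small in $p$. In particular, the last inequality of (H) holds.

As $v\to\infty$, the function $s\mapsto\log\mathbb E(2\cosh(\sqrt v\,g))^s-s^2v/2$ tends to $\log2$ and its derivative tends to zero, locally uniformly on $(0,\infty)$. By (2.2), $\int_0^v(1-\gamma)\to2\log2/m^2$. Also $v-\theta(q)\to\beta^2$. So
$$f(q)=\beta^2-\frac{2\log2}{m^2}+o(1),$$
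which vanishes for some $m=m_0+o(1)$. Fix this $m$.

It remains to check the sign of $f(u)$ for $u>0$. Put $w=\xi'(u)$.

- If $w\ge\sqrt p$, then (2.1) and (9.1) show that $\gamma(\xi'(u))-u$ is strictly decreasing on this range. It vanishes at $q$, so $f(u)<f(q)=0$ for $u\ne q$.
- If $w\le u$, then $f(u)\le w^2/2-(1-1/p)uw<0$.
- If $u<w<\sqrt p$, then $1-u=O(p^{-1}\log p)$, and
$$f(u)=w\big(1-(1-\tfrac1p)u\big)-\int_0^w(1-\gamma)\le Cw\,\frac{\log p}p-\frac12\min(w,1)<0.\qquad∎$$
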